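\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Polynomial testing and individual Riesz transforms]{Polynomial testing, failure of ellipticity, and two weight boundedness of individual Riesz transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R_j^{\alpha,n}$ be a single component of the $\alpha$-fractional Riesz transform in $\R^n$. We characterize the pairs of locally finite measures for which it is bounded from $L^2(\sigma)$ to $L^2(\omega)$: it is necessary and sufficient that the operator and its dual be bounded on polynomials of a fixed degree cut off to cubes. There is no geometric, energy, Muckenhoupt or weak boundedness hypothesis, and common point masses are allowed. The same holds for every smooth homogeneous kernel that degenerates like a system of polynomials. We also show that the polynomials cannot be replaced by indicators of sets once the kernel has a zero, and that the characterization fails for a real analytic kernel with a transcendental zero set.
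\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The two weight problem for a singular integral $T$ is to describe the locally finite positive Borel measures $\sigma$ and $\omega$ for which
\begin{equation}\label{norm}
\Vert T(f\sigma)\Vert_{L^2(\omega)}\lesssim\Vert f\Vert_{L^2(\sigma)}.
\end{equation}
For the Hilbert transform it was solved in \cite{LaSaShUr}, \cite{Lac} and \cite{Hyt}. In higher dimensions the model operator is the vector $\mathbf{R}^{\alpha,n}$, $0\le\alpha<n$, whose components $R_j^{\alpha,n}$ have kernels $z_j/|z|^{n+1-\alpha}$. Our starting point is the following theorem of Sawyer, Shen and Uriarte-Tuero.

\begin{theorem}[\cite{SaShUr}]\label{line}
Suppose that $\sigma$ and $\omega$ share no point mass and that one of them is carried by a line. Then \eqref{norm} for $\mathbf{R}^{\alpha,n}$ is equivalent to the two $\mathcal{A}_2^\alpha$ conditions, the two testing conditions on indicators of cubes, and the weak boundedness property.
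\end{theorem}

The line was replaced by a $C^{1,\delta}$ curve in \cite{SaShUr2}, and recently by a $C^{1,\mathrm{Dini}}$ curve in \cite{LiShSaWi}. Related theorems hold for the Cauchy transform from a line to a half plane \cite{LaSaShUrWi}, for weights of uniformly full dimension \cite{LaWi}, and for doubling measures \cite{AlSaUr}. The geometric hypotheses serve to verify energy conditions, which in general are not necessary \cite{Saw}.

All of these theorems include a Muckenhoupt condition, whose necessity for general measures comes from ellipticity of the kernel. A single Riesz transform is not elliptic. As observed in \cite[Remark 1]{SaShUr}, $R_j^{\alpha,n}$ is the zero operator when both measures lie in $\{x_j=0\}$, so its boundedness implies neither the Muckenhoupt nor the energy conditions. Even for doubling weights its two weight inequality is unstable under rotations \cite{AlLuSaUr}. To our knowledge no characterization for arbitrary measures has been given.

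\begin{problem}\label{prob}
For $n\ge2$, characterize \eqref{norm} for an individual Riesz transform $R_j^{\alpha,n}$.
\end{problem}

We solve this problem for the following class of kernels.

\begin{definition}\label{alg}
Let $0\le\alpha<n$. A smooth map $\mathbf{K}:\R^n\setminus\{0\}\to\R^m$, homogeneous of degree $\alpha-n$, is an \emph{algebraic kernel} if there are homogeneous polynomials $\mathbf{P}=(P_1,\dots,P_q)$ of a common degree, smooth homogeneous maps $\mathbf{E}_i$ and $c>0$ such that
\[
\mathbf{K}=\sum_{i=1}^qP_i\mathbf{E}_i\qquad\text{and}\qquad|\mathbf{K}|\ge c|\mathbf{P}|\ \text{ on }\mathbb{S}^{n-1}.
\]
\end{definition}

Every kernel $P(z)/|z|^{n-\alpha+d}$, with $P$ a homogeneous polynomial of degree $d$, is algebraic. This covers each $R_j^{\alpha,n}$, the Riesz transforms of higher order, and the real and imaginary parts of the Cauchy and Beurling transforms. Any subfamily of $\mathbf{R}^{\alpha,n}$ is algebraic, and so is any smooth homogeneous vector kernel without zeros. In the plane every odd or even real analytic scalar kernel is algebraic, as one sees by dividing out the linear forms that vanish on its zero set.

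Let $\fN$ be the norm in \eqref{norm}, and let $\fT$ and $\fT^\ast$ be the best constants in
\begin{align}
\int_{3Q}|T(\one_Qp\,\sigma)|^2d\omega&\le\fT^2\int_Qp^2d\sigma,\label{test}\\
\int_{3Q}|T^\ast(\one_Qp\,\omega)|^2d\sigma&\le(\fT^\ast)^2\int_Qp^2d\omega,\label{dualtest}
\end{align}
for all cubes $Q$ and all polynomials $p$ of degree at most $D$. All three constants are taken uniformly over the smooth truncations defined in the next section.

\begin{theorem}\label{main}
For each algebraic kernel there are $D$ and $C$ such that, for all locally finite positive Borel measures $\sigma$ and $\omega$ on $\R^n$,
\[
\max\{\fT,\fT^\ast\}\le\fN\le C(\fT+\fT^\ast).
\]
\end{theorem}

The next result shows that the polynomials are needed, and that `algebraic' cannot be weakened to `real analytic'. In it the integrals on the left of \eqref{test} and \eqref{dualtest} may be extended over all of $\R^n$.

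\begin{theorem}\label{sharp}
\begin{enumerate}
\item Suppose that an algebraic kernel vanishes at some point of $\mathbb{S}^{n-1}$, but not identically. Then there are measures with $\fN=\infty$ for which both testing conditions hold with $\one_Qp$ replaced by the indicator of an arbitrary bounded Borel set.
\item For $n=6$ and $0\le\alpha<6$ there are a real analytic kernel, homogeneous of degree $\alpha-6$, and measures with $\fN=\infty$ for which \eqref{test} and \eqref{dualtest} hold for every $D$.
\end{enumerate}
\end{theorem}

Specializing these two theorems, we obtain the answer to Problem \ref{prob}.

\begin{theorem}\label{final}
Let $n\ge2$, $0\le\alpha<n$ and $1\le j\le n$. There is $D=D(n,\alpha)$ such that, for arbitrary locally finite measures, $R_j^{\alpha,n}$ is bounded from $L^2(\sigma)$ to $L^2(\omega)$ if and only if it satisfies \eqref{test} and \eqref{dualtest}. Testing on indicators, even of all bounded Borel sets, is not sufficient.
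\end{theorem}

\begin{remark}
For the full vector $\mathbf{R}^{\alpha,n}$, Theorem \ref{main} dispenses with both the line in Theorem \ref{line} and the energy conditions, at the price of a larger family of test functions. We do not prove that indicators suffice for the full vector. Nor do we determine the least admissible $D$, which for $R_j^{\alpha,n}$ may well be $1$.
\end{remark}

We use the random grids of Nazarov, Treil and Volberg \cite{NTV}, and the weighted Alpert wavelets and polynomial testing conditions of Rahm, Sawyer and Wick \cite{RaSaWi}; see also \cite{Saw2}. Lemma \ref{embed} is a variant of the matrix Carleson embedding theorem of Culiuc and Treil \cite{CuTr}, and its proof follows theirs. Their theorem was applied to well localized dyadic operators in \cite{BiCuTrWi}.

The energy conditions are replaced by the following device. The polynomial $p_I$ that best approximates $f$ on a cube $I$ cannot be continued outside $I$, since it may be very large there in $L^2(\sigma)$. We write $p_I=c_I+u_I$, where $c_I$ is a least squares fit of low degree against a weight with tails. Then $c_I$ can be continued to the whole space, while the field of $\one_Iu_I\sigma$ outside $I$ is square summable over $I$. The two pieces are martingales on two different trees, and the embedding lemma applies to each of them.

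\section{Definitions}

Functions are real valued, and cubes are half open with sides parallel to the axes. Constants depend only on $n$, the kernel and the cutoff $\phi$ below.

\subsection{Truncations and parameters}

Fix a smooth nonincreasing $\phi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. A \emph{truncation} of $\mathbf{K}$ is a scalar kernel $K$ obtained by multiplying one component of $\mathbf{K}$ by $\phi(|z|/b)-\phi(|z|/a)$, where $0<a<b$. We write
\[
Tf(x)=T(f\sigma)(x)=\int K(x-y)f(y)\,d\sigma(y),
\]
and $T^\ast$ has kernel $K(-z)$.

Replacing $P_i$ by $|z|^{2n}P_i$ and $\mathbf{E}_i$ by $|z|^{-2n}\mathbf{E}_i$, we may assume that the degree $d$ of $\mathbf{P}$ is at least $2n$. Put $\tau=n-\alpha+d$. Every truncation then has the form
\begin{equation}\label{form}
K=\sum_iP_iE_i,\qquad|\partial^\gamma E_i(z)|\le C_\gamma|z|^{-\tau-|\gamma|},
\end{equation}
with constants independent of $a$ and $b$. Fix an integer $N>2\tau$ and set
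\[
\kappa=N+1,\qquad\varepsilon=2^{-N},\qquad\lambda=2^n\varepsilon\le\tfrac14.
\]
We take $D\ge d+\kappa$, and large enough for Lemma \ref{muck}. Let $\cV$ and $\cV_0$ be the spaces of polynomials of degree at most $D$ and at most $d$ respectively. The first inequality in Theorem \ref{main} is trivial, so until Section \ref{secsharp} we assume $\fT+\fT^\ast<\infty$.

\subsection{A substitute for the Muckenhoupt condition}

The next lemma is the only place in the proof of Theorem \ref{main} where the lower bound on $|\mathbf{K}|$ is used.

\begin{lemma}\label{muck}
If $D$ is large enough, then for every cube $Q$,
\[
\int_Q\int_Q|\mathbf{P}(x-y)|^2\,d\sigma(y)\,d\omega(x)\le C\fT^2\ell(Q)^{2\tau}.
\]
\end{lemma}

\begin{proof}
Let $S$ be a cube of side $\ell$ and let $x\in3S\setminus2S$. After rescaling, the maps $y\mapsto\ell^\tau\mathbf{E}_i(x-y)$ are uniformly bounded and Lipschitz on $S$. They can therefore be approximated to any prescribed accuracy by polynomials of bounded degree. Since $|\mathbf{K}(x-y)|\gtrsim\ell^{-\tau}|\mathbf{P}(x-y)|$, for large $D$ there is a vector $\mathbf{q}$ with entries in $\cV$ such that
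\[
|\mathbf{K}(x-y)-\mathbf{q}(y)|\le\tfrac12|\mathbf{K}(x-y)|,\qquad y\in S.
\]
Thus, if $\{e_l\}$ is an orthonormal basis of $\cV$ in $L^2(\one_S\sigma)$,
\[
\int_S|\mathbf{K}(x-y)|^2d\sigma(y)\le\frac43\sum_l\Big|\int_S\mathbf{K}(x-y)e_l(y)\,d\sigma(y)\Big|^2.
\]
Integrate in $x$ and use \eqref{test}, with $a$ small and $b$ large, to get
\begin{equation}\label{offset}
\int_{3S\setminus2S}\int_S|\mathbf{P}(x-y)|^2d\sigma(y)\,d\omega(x)\le C\fT^2\ell^{2\tau}.
\end{equation}
Now let $x\ne y$ be points of $Q$ and put $t=|x-y|_\infty$. If $S$ has side $\ell\in[0.75t,0.85t]$ and center $c$ with $|c-y|_\infty\le0.05t$, then $y\in S$ and $x\in3S\setminus2S$. These parameters $(c,\ell)$ have measure at least $c_n>0$ for $\ell^{-n-1}dc\,d\ell$. Integrating \eqref{offset} against this measure over $c\in2Q$ and $\ell\le\ell(Q)$ gives the lemma, because $2\tau>n$ and $\mathbf{P}(0)=0$.
\end{proof}

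Two consequences follow from Hilbert--Schmidt estimates. First, each truncation $T$ is bounded from $L^2(\sigma)$ to $L^2(\omega)$, since $|K|\le Ca^{-\tau}|\mathbf{P}|$ and $K(z)=0$ for $|z|>2b$. We fix one truncation, and must bound $\Vert T\Vert$ independently of $a$ and $b$. Second, for every cube $S$, $p\in\cV$ and $A\ge3$,
\begin{equation}\label{wide}
\Vert\one_{AS}T(\one_Sp)\Vert_{L^2(\omega)}\le C_A\fT\Vert\one_Sp\Vert_{L^2(\sigma)}.
\end{equation}

\subsection{Alpert projections and good cubes}\label{good}

Given a cube $Q_0$, let $\cD_k$ be its dyadic subcubes of generation $k\ge0$ and let $\cD=\bigcup_k\cD_k$. We write $k(I)$ for the generation of $I$, $\pi I$ for its parent and $\pi^jI$ for its $j$-fold parent.

Let $\mathbb{E}_k^\mu$ be the orthogonal projection in $L^2(\one_{Q_0}\mu)$ onto the functions that agree with an element of $\cV$ on each cube of $\cD_k$. These projections increase to the identity. Put
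\[
\triangle_{-1}^\mu=\mathbb{E}_0^\mu,\qquad\triangle_k^\mu=\mathbb{E}_{k+1}^\mu-\mathbb{E}_k^\mu,\qquad\triangle_J^\mu=\one_J\triangle_{k(J)}^\mu .
\]
The $\triangle_J^\mu$ are mutually orthogonal projections. Each depends only on $J$ and $\mu$, and annihilates the functions that agree with an element of $\cV$ on $J$.

A cube $J\in\cD$ is \emph{good} if
\[
\dist(J,\partial\pi^jJ)\ge2^{j/2}\ell(J)\qquad\text{for }\mathbf{r}\le j\le k(J),
\]
and \emph{bad} otherwise. A function is good if its projections on all bad cubes vanish.

Let $f\in L^2(\sigma)$ and $g\in L^2(\omega)$ have compact support and norm one. Translate the lattice of cubes of side $L$, with all their dyadic subcubes, by a vector uniformly distributed in $[0,L)^n$. Given the cubes of generation $k$, the position of each of them within its ancestors is uniformly distributed. So it is bad with conditional probability at most $C_n\sum_{j\ge\mathbf{r}}2^{-j/2}$. Hence the expected squared norms of the bad parts of $f$ and $g$ are at most $C_n2^{-\mathbf{r}/2}$.

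If $L$ is large, then with probability at least $\frac12$ both supports lie in one cube $Q_0$ of side $L$. We may therefore choose $Q_0$ so that
\[
|\langle Tf,g\rangle_\omega|\le|\langle Tf_{\mathrm{good}},g_{\mathrm{good}}\rangle_\omega|+C_n2^{-\mathbf{r}/4}\Vert T\Vert.
\]
Fix $\mathbf{r}$ so that the last term is at most $\frac12\Vert T\Vert$. Since $\Vert T\Vert<\infty$, Theorem \ref{main} will follow from
\begin{equation}\label{goal}
|\langle Tf,g\rangle_\omega|\le C(\fT+\fT^\ast)\Vert f\Vert_{L^2(\sigma)}\Vert g\Vert_{L^2(\omega)}
\end{equation}
for good $f$ and $g$ supported in $Q_0$. We may assume that their expansions are finite.

\subsection{Embedding lemma}

Consider a finite rooted tree with root $o$. To each vertex $\theta$ attach a Hilbert space $X_\theta$ of dimension at most $M$, a linear map $a_\theta$ from $X_\theta$ to some Hilbert space, and a contraction
\[
A_\theta:X_\theta\to\bigoplus_{\theta'\text{ a child of }\theta}X_{\theta'}.
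\]
For a family of vectors $x_\theta\in X_\theta$ put $d_\theta=(x_{\theta'})_{\theta'}-A_\theta x_\theta$. We call the family a \emph{martingale} if each $d_\theta$ is orthogonal to the range of $A_\theta$. We call it \emph{free below} $\theta$ if $d$ vanishes at $\theta$ and at all its descendants. On the subtree of $\theta$ such a family is determined linearly by $x_\theta$.

\begin{lemma}[\textbf{Embedding Lemma}]\label{embed}
Suppose that for every $\theta$ and every family free below $\theta$,
\begin{equation}\label{free}
\sum_{\theta'\text{ in the subtree of }\theta}\Vert a_{\theta'}x_{\theta'}\Vert^2\le\mathfrak{C}\Vert x_\theta\Vert^2.
\end{equation}
Then every martingale satisfies
\[
\sum_\theta\Vert a_\theta x_\theta\Vert^2\le C_M\mathfrak{C}\Big(\Vert x_o\Vert^2+\sum_\theta\Vert d_\theta\Vert^2\Big).
\]
\end{lemma}

\begin{proof}
Normalize $\mathfrak{C}=1$ and write the left side of \eqref{free} as $\langle B_\theta x_\theta,x_\theta\rangle$. Then
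\[
0\le B_\theta\le1,\qquad B_\theta=a_\theta^\ast a_\theta+A_\theta^\ast\Big(\bigoplus_{\theta'}B_{\theta'}\Big)A_\theta.
\]
Given a martingale and $1\le t\le2$, let
\[
\Phi_\theta=\min_{y\in X_\theta}\big\{\Vert x_\theta-y\Vert^2+t\langle B_\theta y,y\rangle\big\}.
\]
The minimum is attained at $y_\theta(t)=(1+tB_\theta)^{-1}x_\theta$. Use the components of $A_\theta y_\theta$ as competitors at the children of $\theta$. Since $d_\theta$ is orthogonal to the range of the contraction $A_\theta$,
\begin{align*}
\sum_{\theta'}\Phi_{\theta'}&\le\Vert x_\theta-y_\theta\Vert^2+\Vert d_\theta\Vert^2+t\langle B_\theta y_\theta,y_\theta\rangle-t\Vert a_\theta y_\theta\Vert^2\\
&=\Phi_\theta+\Vert d_\theta\Vert^2-t\Vert a_\theta y_\theta\Vert^2.
\end{align*}
Summing over the tree and using $\Phi_o\le\Vert x_o\Vert^2$ gives
\[
\sum_\theta\Vert a_\theta y_\theta(t)\Vert^2\le\Vert x_o\Vert^2+\sum_\theta\Vert d_\theta\Vert^2.
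\]
Finally, $\det(1+tB_\theta)\,a_\theta y_\theta(t)$ is a polynomial in $t$ of degree less than $M$ that equals $a_\theta x_\theta$ at $t=0$, and the determinant is at most $3^M$ on $[1,2]$. Hence $\Vert a_\theta x_\theta\Vert^2\le C_M\int_1^2\Vert a_\theta y_\theta(t)\Vert^2dt$, and the lemma follows.
\end{proof}

\section{Sufficiency of polynomial testing}

In this section we prove \eqref{goal}. Every function to which $T$ is applied, polynomials included, is set equal to zero outside $Q_0$. Norms without a subscript are those of $L^2(\sigma)$ or $L^2(\omega)$, as appropriate, and $\mathbb{E}_k=\mathbb{E}_k^\sigma$. For $I\in\cD$ put
\[
\sD_I=\sum_{J\text{ good},\ \pi^{\mathbf{r}}J=I}\triangle_J^\omega.
\]
These are mutually orthogonal projections, and the range of $\sD_I$ consists of functions supported in $I$.

\subsection{Weights with tails}

Define weights on $Q_0$ by
\[
w_{Q_0}=(1-\lambda)^{-1}\one_{Q_0},\qquad w_I=\one_I+\varepsilon w_{\pi I}.
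\]
We write $\langle\cdot,\cdot\rangle_I$ and $\Vert\cdot\Vert_I$ for the inner product and norm of $L^2(\one_I\sigma)$, and $\langle\cdot,\cdot\rangle_{w_I}$ and $\Vert\cdot\Vert_{w_I}$ for those of $L^2(w_I\sigma)$. The weights of the children of $I$ add up to $\one_I+\lambda w_I$. By induction, for $I\in\cD_k$ and $l\ge k$,
\begin{equation}\label{weights}
\begin{gathered}
\sum_{j=0}^k\varepsilon^j\one_{\pi^jI}\le w_I\le2\sum_{j=0}^k\varepsilon^j\one_{\pi^jI},\\
\sum_{I'\in\cD_k}w_{I'}\le2,\qquad\sum_{S\in\cD_l,\ S\subset I}w_S\le2w_I.
\end{gathered}
\end{equation}
For $I,I'\in\cD_k$ let $\Omega(I,I')$ be the constant value of $w_I$ on $I'$.

\begin{lemma}\label{markov}
We have $\sum_{I'\in\cD_k}\Omega(I,I')w_{I'}\le4w_I$. Moreover, there are numbers $\mathsf{q}(I,J)>0$, for $I\in\cD_k$ and $J\in\cD_{k+1}$, such that
\[
\sum_{I\in\cD_k}\mathsf{q}(I,J)=1,\qquad w_I=\sum_{J\in\cD_{k+1}}\mathsf{q}(I,J)w_J.
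\]
\end{lemma}

\begin{proof}
For $0\le j\le k$ let $\mathsf{A}_j$ be the matrix on $\cD_k$ with entry $2^{-jn}$ when $\pi^jI=\pi^jI'$, and $0$ otherwise. These matrices are doubly stochastic projections, and $\mathsf{A}_i\mathsf{A}_j=\mathsf{A}_{\max(i,j)}$. We have $\Omega=\sum_j\mu_j\mathsf{A}_j$, where $\mu_j=\lambda^j$ for $j<k$ and $\mu_k=\lambda^k/(1-\lambda)$.

Put $t_j=\mu_0+\dots+\mu_j$ and $t_{-1}=0$, so that $t_k=(1-\lambda)^{-1}$. Entrywise $\Omega^2\le2t_k\Omega\le4\Omega$, which is the first assertion.

The function $\varphi(t)=t/(1+\lambda t)$ is increasing, with $\varphi(0)=0$ and $\varphi(t_k)=1$. Hence
\[
\Pi=\Omega(1+\lambda\Omega)^{-1}=\sum_{j=0}^k\big(\varphi(t_j)-\varphi(t_{j-1})\big)\mathsf{A}_j
\]
is doubly stochastic with positive entries. The identity $\Omega=\Pi(1+\lambda\Omega)$ says that $w_I=\sum_{I'}\Pi(I,I')(\one_{I'}+\lambda w_{I'})$. So we may take $\mathsf{q}(I,J)=\Pi(I,\pi J)$.
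\end{proof}

\subsection{The far field}

Let $J$ be good with $\pi^{\mathbf{r}}J=I$. For $x\in J$ and $y\notin I$, let $R_i(x,y)$ be the remainder in the Taylor expansion of $x\mapsto E_i(x-y)$ of degree $\kappa-1$ about the center of $J$. With $\varrho=\dist(y,J)$, \eqref{form} gives
\begin{equation}\label{taylor}
|R_i(x,y)|+\varrho|\nabla_yR_i(x,y)|\le C\Big(\frac{\ell(J)}{\varrho}\Big)^\kappa\varrho^{-\tau}.
\end{equation}
The product of $P_i(x-y)$ with the Taylor polynomial belongs to $\cV$ as a function of $x$. So if $h$ vanishes on $I$,
\begin{equation}\label{cancel}
\triangle_J^\omega Th=\triangle_J^\omega\Big(x\mapsto\sum_i\int P_i(x-y)R_i(x,y)h(y)\,d\sigma(y)\Big).
\end{equation}

\begin{lemma}\label{far}
If $h$ vanishes on $F=\pi^jI$, where $j\ge0$, then
\[
\Vert\sD_ITh\Vert\le C\fT2^{-j\kappa/2}\Vert h\Vert_{w_F}.
\]
\end{lemma}

\begin{proof}
For $y\notin F$, goodness gives $\varrho\ge2^{j/2}\ell(J)$. Decompose this region into dyadic annuli about $J$ and apply \eqref{taylor} and Lemma \ref{muck}. The kernel in \eqref{cancel} then has Hilbert--Schmidt norm at most $C\fT2^{-j\kappa/2}$ on $J\times(Q_0\setminus F)$. There are at most $2^{n\mathbf{r}}$ cubes $J$, so $\Vert\sD_ITh\Vert\le C\fT2^{-j\kappa/2}\Vert h\Vert$.

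Apply this estimate, with $j+l$ in place of $j$, to the restriction of $h$ to $\pi^{l+1}F\setminus\pi^lF$. By \eqref{weights} that restriction has norm at most $2^{(l+1)N/2}\Vert h\Vert_{w_F}$. The sum over $l\ge0$ converges since $\kappa>N$.
\end{proof}

\subsection{Reduction to the triangular estimate}

\begin{proposition}\label{tri}
For every $f\in L^2(\one_{Q_0}\sigma)$,
\[
\sum_{I\in\cD}\Vert\sD_IT\mathbb{E}_{k(I)}f\Vert^2\le C\fT^2\Vert f\Vert^2.
\]
\end{proposition}

Assume this for the moment, and expand $\langle Tf,g\rangle_\omega=\sum_{j,k}\langle T\triangle_j^\sigma f,\triangle_k^\omega g\rangle_\omega$. Since $g$ is good, the terms with $j<k-\mathbf{r}$ add up to $\sum_I\langle T\mathbb{E}_{k(I)}f,\sD_Ig\rangle_\omega$, which is controlled by the proposition. The terms with $k<j-\mathbf{r}$ are controlled by the proposition for $T^\ast$, whose kernel is also algebraic.

For the remaining terms put $h_k=\sum_{|j-k|\le\mathbf{r}}\triangle_j^\sigma f$. This function is in $\cV$ on each cube of generation $k+\mathbf{r}+1$. If $k\ge\mathbf{r}$ and $I\in\cD_{k-\mathbf{r}}$, we apply \eqref{wide} to the boundedly many pieces of $\one_Ih_k$, and Lemma \ref{far} to the rest of $h_k$. This gives $\Vert\sD_ITh_k\Vert\le C\fT\Vert h_k\Vert_{w_I}$, and so by \eqref{weights}
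\[
|\langle Th_k,\triangle_k^\omega g\rangle_\omega|\le C\fT\Vert h_k\Vert\,\Vert\triangle_k^\omega g\Vert.
\]
For $k<\mathbf{r}$ the same bound follows directly from \eqref{wide}. Summing in $k$ proves \eqref{goal}. It remains to prove Proposition \ref{tri}.

\subsection{Splitting the polynomial averages}

We regard $\cV_0$ as a subspace of $L^2(\one_{Q_0}\sigma)$. Let $p_I\in\cV$ agree with $\mathbb{E}_{k(I)}f$ on $I$, and let $c_I$ be the orthogonal projection of $f$ onto $\cV_0$ in $L^2(w_I\sigma)$. Put $\beta_{Q_0}=0$ and
\[
u_I=p_I-c_I,\qquad\beta_I=c_I-c_{\pi I},\qquad\rho_I=p_I-c_{\pi I},
\]
the last two for $I\ne Q_0$. For $I\ne Q_0$ define $G_I:\cV\to\cV_0$ by
\[
\langle G_Ip,v\rangle_{w_I}=\langle p,v\rangle_I,\qquad v\in\cV_0.
\]
Taking $v=G_Ip$, and using $\one_I\le w_I$, we find
\begin{equation}\label{contract}
\Vert p\Vert_I^2-\Vert p-G_Ip\Vert_I^2=2\Vert G_Ip\Vert_{w_I}^2-\Vert G_Ip\Vert_I^2\ge\Vert G_Ip\Vert_{w_I}^2.
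\end{equation}
Since $w_I=\one_I+\varepsilon w_{\pi I}$, and $f-c_{\pi I}$ is orthogonal to $\cV_0$ in $L^2(w_{\pi I}\sigma)$, for $v\in\cV_0$ we have
\[
\langle\beta_I,v\rangle_{w_I}=\langle f-c_{\pi I},v\rangle_{w_I}=\langle f-c_{\pi I},v\rangle_I=\langle\rho_I,v\rangle_I.
\]
Therefore
\begin{equation}\label{recursion}
\beta_I=G_I\rho_I,\qquad u_I=(1-G_I)\rho_I,\qquad\rho_I=u_{\pi I}+\triangle_{\pi I}^\sigma f\ \text{ on }I.
\end{equation}
The sum of $\Vert\rho_I\Vert_I^2$ over the children $I$ of a cube $H$ is $\Vert u_H\Vert_H^2+\Vert\triangle_H^\sigma f\Vert^2$. Also $\Vert u_{Q_0}\Vert\le\Vert\mathbb{E}_0f\Vert$. Hence \eqref{contract} telescopes to give
\begin{equation}\label{square}
\sum_{I\in\cD}\Vert\beta_I\Vert_{w_I}^2\le\Vert f\Vert^2.
\end{equation}
For $v\in\cV_0$ and $I\neq Q_0$ we also have $\langle u_I,v\rangle_I=\langle\beta_I,v\rangle_{w_I}-\langle\beta_I,v\rangle_I=\varepsilon\langle\beta_I,v\rangle_{w_{\pi I}}$. Thus
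\begin{equation}\label{moment}
|\langle u_I,v\rangle_I|\le\Vert\beta_I\Vert_{w_I}\Vert v\Vert_{w_I},\qquad v\in\cV_0.
\end{equation}
This holds for $I=Q_0$ as well, since both sides then vanish. We now decompose
\begin{equation}\label{split}
\sD_IT\mathbb{E}_{k(I)}f=\sD_ITc_I+\sD_IT(\one_Iu_I)+\sD_IT\big(\one_{Q_0\setminus I}(\mathbb{E}_{k(I)}f-c_I)\big).
\end{equation}
We call these terms the global paraproduct, the local paraproduct and the error. We will show that for each of them the sum over $I$ of the squared norms is at most $C\fT^2\Vert f\Vert^2$.

\subsection{The error term}\label{error}

We first extend \eqref{moment} to Lipschitz multiples of $v$.

\begin{lemma}\label{silent}
There are numbers $e_I$ with $\sum_Ie_I^2\le C\Vert f\Vert^2$ such that, for all $v\in\cV_0$ and all Lipschitz functions $\psi$ on $I$,
\[
\Big|\int_Iu_Iv\psi\,d\sigma\Big|\le Ce_I\Vert v\Vert_{w_I}\big(\sup|\psi|+\ell(I)\operatorname{Lip}\psi\big).
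\]
\end{lemma}

\begin{proof}
For $l\ge0$ let $\mathcal{S}_l$ consist of the cubes $S\subset I$ of generation $k(I)+l$. Put
\[
b_l^2=\sum_{S\in\mathcal{S}_l}\big(\Vert\beta_S\Vert_{w_S}^2+\Vert\triangle_S^\sigma f\Vert^2\big),\qquad e_I=\sum_{l\ge0}2^{-l}b_l.
\]
By \eqref{square} and Minkowski's inequality, $\sum_Ie_I^2\le8\Vert f\Vert^2$.

Let $U_l=\sum_{S\in\mathcal{S}_l}\one_Su_S$. By \eqref{recursion}, $\Vert U_{l+1}-U_l\Vert\le b_l+b_{l+1}$. Normalize the last factor in the lemma to be $1$, and write $\psi=\sum_{l\ge0}\psi_l$, where $\psi_l$ is constant on the cubes of $\mathcal{S}_l$ and $|\psi_l|\le C2^{-l}$. By \eqref{moment} and \eqref{weights},
\[
\Big|\int U_lv\psi_l\,d\sigma\Big|\le C2^{-l}\sum_{S\in\mathcal{S}_l}\Vert\beta_S\Vert_{w_S}\Vert v\Vert_{w_S}\le C2^{-l}b_l\Vert v\Vert_{w_I}.
\]
Also $|\int(U_0-U_l)v\psi_l\,d\sigma|\le C2^{-l}(b_0+\dots+b_l)\Vert v\Vert_I$. Add these two bounds and sum in $l$.
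\end{proof}

Let $k=k(I)$ and $\gamma_l=\sum_{S\in\cD_l}\one_S\beta_S$. Writing each $c_{I'}$ as $c_{Q_0}$ plus increments, we obtain
\begin{equation}\label{outside}
\one_{Q_0\setminus I}(\mathbb{E}_kf-c_I)=\sum_{I'\in\cD_k\setminus\{I\}}\one_{I'}u_{I'}+\sum_{j=0}^{k-1}\big(\gamma_{k-j}-\beta_{\pi^jI}\big).
\end{equation}

The $j$th term of the second sum vanishes on $F=\pi^jI$. By Lemma \ref{far}, its image under $\sD_IT$ has norm at most
\[
C\fT2^{-j\kappa/2}\big(\Vert\gamma_{k(F)}\Vert_{w_F}+\Vert\beta_F\Vert_{w_F}\big).
\]
For fixed $j$, each $F$ arises from $2^{jn}$ cubes $I$. By \eqref{weights} and \eqref{square}, the sum over $I$ of the squares of these bounds is at most $C\fT^22^{j(n-\kappa)}\Vert f\Vert^2$. Since $\kappa>n$, Minkowski's inequality in $j$ disposes of the second sum.

For the first sum, put $\ell=\ell(I)$ and $t=1+\dist(I,I')/\ell$. Let $J$ be good with $\pi^{\mathbf{r}}J=I$. Then $\dist(y,J)\approx t\ell$ for $y\in I'$. For $x\in J$ apply Lemma \ref{silent} with $v=P_i(x-\cdot)$ and $\psi=R_i(x,\cdot)$. By \eqref{taylor},
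\[
\Big|\int_{I'}P_i(x-y)R_i(x,y)u_{I'}(y)\,d\sigma(y)\Big|\le Ct^{-\kappa}(t\ell)^{-\tau}e_{I'}\Vert P_i(x-\cdot)\Vert_{w_{I'}}.
\]
The cubes $J$ and $\pi^jI'$ lie in a common cube of side $C(t+2^j)\ell$. So Lemma \ref{muck} and $N>2\tau$ give
\[
\int_J\Vert P_i(x-\cdot)\Vert_{w_{I'}}^2d\omega(x)\le C\fT^2\sum_{j\ge0}2^{-jN}\big((t+2^j)\ell\big)^{2\tau}\le C\fT^2(t\ell)^{2\tau}.
\]
In view of \eqref{cancel} we conclude that $\Vert\sD_IT(\one_{I'}u_{I'})\Vert\le C\fT t^{-\kappa}e_{I'}$. The symmetric matrix $(t^{-\kappa})$ on $\cD_k$ has bounded row sums, so Schur's test bounds the contribution of the first sum in \eqref{outside} by $C\fT^2\sum_{I'}e_{I'}^2$. This proves the required estimate for the error.

\subsection{The global paraproduct}\label{global}

For $v\in\cV_0$ and $F\in\cD$ we claim
\begin{equation}\label{carleson}
\sum_{I\subset F}\Vert\sD_ITv\Vert^2\le C\fT^2\Vert v\Vert_{w_F}^2.
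\end{equation}
Indeed, the part $\one_Fv$ is handled by orthogonality and \eqref{test}. By Lemma \ref{far}, the rest of $v$ contributes at most $C\fT^2\sum_j2^{j(n-\kappa)}\Vert v\Vert_{w_F}^2$.

Fix a last generation $k_0$. We apply Lemma \ref{embed} on the tree whose vertices are all sequences $\theta=(I_0,\dots,I_k)$ with $I_j\in\cD_j$ and $k\le k_0$. The cubes $I_j$ need not be nested, and the children of $\theta$ are its extensions by one term. Let
\[
\mathsf{q}_\theta=\prod_{j=1}^k\mathsf{q}(I_{j-1},I_j).
\]
By Lemma \ref{markov}, the numbers $\mathsf{q}_\theta$ of the sequences ending in a given cube add up to $1$. If $\theta$ ends in $I$, let $X_\theta$ be $\cV_0$ with squared norm $\mathsf{q}_\theta\Vert v\Vert_{w_I}^2$, and set
\[
A_\theta v=(v)_{\theta'},\qquad a_\theta v=\mathsf{q}_\theta^{1/2}\,\sD_ITv,\qquad x_\theta=c_I.
\]
Lemma \ref{markov} shows that $A_\theta$ is an isometry when $k<k_0$. It also shows that $(x_\theta)$ is a martingale, because for $v\in\cV_0$
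\[
\sum_J\mathsf{q}(I,J)\langle c_J-c_I,v\rangle_{w_J}=\sum_J\mathsf{q}(I,J)\langle f-c_I,v\rangle_{w_J}=\langle f-c_I,v\rangle_{w_I}=0.
\]
Consequently
\[
\Vert x_o\Vert^2+\sum_\theta\Vert d_\theta\Vert^2=\sum_{I\in\cD_{k_0}}\Vert c_I\Vert_{w_I}^2\le2\Vert f\Vert^2.
\]

To verify \eqref{free}, let $\theta$ end in $F\in\cD_k$. For $J\in\cD_l$ with $k\le l\le k_0$, write the total weight of the vertices of the subtree of $\theta$ that end in $J$ as $\mathsf{q}_\theta\,\mathsf{q}(F,J)$. Iterating Lemma \ref{markov} gives $w_F=\sum_{J\in\cD_l}\mathsf{q}(F,J)w_J$. Since $w_J\ge1$ on $J$, it follows that $\mathsf{q}(F,J)\le\Omega(F,F')$, where $F'$ is the cube of $\cD_k$ containing $J$.

A free family is constant, equal to some $v\in\cV_0$. By \eqref{carleson} and Lemma \ref{markov}, the left side of \eqref{free} is at most
\[
\mathsf{q}_\theta\sum_{F'\in\cD_k}\Omega(F,F')\sum_{J\subset F'}\Vert\sD_JTv\Vert^2\le C\fT^2\mathsf{q}_\theta\Vert v\Vert_{w_F}^2.
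\]
Thus Lemma \ref{embed} applies, and on letting $k_0\to\infty$ we get
\[
\sum_I\Vert\sD_ITc_I\Vert^2\le C\fT^2\Vert f\Vert^2.
\]

\subsection{The local paraproduct}

The term $I=Q_0$ is bounded by \eqref{test}. For the others we apply Lemma \ref{embed} on the dyadic tree below each child of $Q_0$, cut off at an arbitrary last generation. Let $X_I$ be $\cV$ regarded as a subspace of $L^2(\one_I\sigma)$. Let $A_Ip$ consist of the restrictions of $(1-G_I)p$ to the children of $I$, and put
\[
a_Ip=\sD_IT\big(\one_I(1-G_I)p\big).
\]
By \eqref{contract}, $A_I$ is a contraction. By \eqref{recursion}, the family $x_I=\rho_I$ is a martingale with $d_I=\triangle_I^\sigma f$, and $a_I\rho_I=\sD_IT(\one_Iu_I)$. The squared norms of the initial values and of the $d_I$ add up to at most $\Vert f\Vert^2$. So it suffices to verify \eqref{free} with $\mathfrak{C}=C\fT^2$.

Fix $F\ne Q_0$ and $p\in\cV$. The free family with value $p$ at $F$ has outputs $\sD_IT(\one_Iu_I^\circ)$, $I\subset F$, where
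\[
u_F^\circ=(1-G_F)p,\qquad u_I^\circ=(1-G_I)u_{\pi I}^\circ\quad\text{for }I\subsetneq F.
\]
We compare it with the polynomials $c_I$ and $u_I$ constructed from the particular function $f=\one_Fp$.

For this $f$ and $I\subset F$ we have $\mathbb{E}_{k(I)}f=f$. By orthogonality and \eqref{test}, the squared norms of the left side of \eqref{split} add up over $I\subset F$ to at most $\fT^2\Vert p\Vert_F^2$. The error and the global paraproduct have already been bounded for every $f$, in Sections \ref{error} and \ref{global}. Therefore
\begin{equation}\label{particular}
\sum_{I\subset F}\Vert\sD_IT(\one_Iu_I)\Vert^2\le C\fT^2\Vert p\Vert_F^2.
\end{equation}

By \eqref{recursion}, $u_I^\circ-u_I=\eta_I$ on $I$, where $\eta_I\in\cV_0$ is defined by
\[
\eta_{\pi F}=c_{\pi F},\qquad\eta_I=(1-G_I)\eta_{\pi I}\quad\text{for }I\subset F.
\]
For $v\in\cV_0$ we have $\langle\eta_I,v\rangle_{w_I}=\varepsilon\langle\eta_{\pi I},v\rangle_{w_{\pi I}}$. Taking $v=\eta_I$ and using $\varepsilon w_{\pi I}\le w_I$ gives $\Vert\eta_I\Vert_{w_I}^2\le\varepsilon\Vert\eta_{\pi I}\Vert_{w_{\pi I}}^2$. Since $2^n\varepsilon\le\frac14$, \eqref{test} yields
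\[
\sum_{I\subset F}\Vert\sD_IT(\one_I\eta_I)\Vert^2\le\fT^2\sum_{I\subset F}\Vert\eta_I\Vert_{w_I}^2\le C\fT^2\Vert c_{\pi F}\Vert_{w_{\pi F}}^2\le C\fT^2\Vert p\Vert_F^2.
\]
Together with \eqref{particular} this proves \eqref{free}. The proof of Proposition \ref{tri}, and hence of Theorem \ref{main}, is complete.

\section{Sharpness of the hypotheses}\label{secsharp}

Here we prove Theorem \ref{sharp}. In both parts we construct a sequence of pairs of finitely supported measures, with disjoint supports, whose testing constants stay bounded while $\fN\to\infty$.

Such a sequence yields a single pair. Since the kernel tends to zero at infinity, we can translate the pairs so far apart that the interaction between different pairs has Hilbert--Schmidt norm at most $1$. The sums of the translated measures are locally finite, satisfy the testing conditions, and have $\fN=\infty$.

\subsection{Indicators do not suffice}

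Let $\mathbf{K}(e)=0$ with $|e|=1$. Choose $\nu$ such that the polynomial $t\mapsto\mathbf{P}(e+t\nu)$ is not identically zero, and let $\mu\ge1$ be its order of vanishing at $t=0$. Since $|\mathbf{K}|\approx|\mathbf{P}|$ near $e$, we have $\mathbf{K}(e+t\nu)=t^\mu\mathbf{a}+O(t^{\mu+1})$ with $\mathbf{a}\ne0$. After shrinking $\nu$, for $0<t\le1$ we have $|\mathbf{K}(e+t\nu)|\le Ct^\mu$, and some component has constant sign and modulus at least $ct^\mu$.

For $1\le i,j\le M$ let $\sigma$ have mass $\sigma_i=4^{i\mu}/M$ at $y_i=-2^{-i}\nu$, and let $\omega$ have mass $\omega_j=4^{j(n-\alpha+\mu)}$ at $x_j=2^je$. By homogeneity,
\[
\sqrt{\sigma_i\omega_j}\,|\mathbf{K}(x_j-y_i)|\approx M^{-1/2},
\]
and one component satisfies the same estimate with constant sign. Hence $\fN\ge cM^{1/2}$.

On the other hand the masses grow geometrically, so $\sum_{y_i\in B}\sqrt{\sigma_i}\le C\sigma(B)^{1/2}$ for every set $B$. Thus for any truncation,
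\[
\Vert T(\one_B\sigma)\Vert_{L^2(\omega)}^2\le\sum_{j=1}^M\frac CM\Big(\sum_{y_i\in B}\sqrt{\sigma_i}\Big)^2\le C\sigma(B).
\]
The dual estimate is the same. This proves part (1).

\subsection{A transcendental kernel}

For $\xi\in\R^3$ let $u(\xi)=\xi_2-\sinh\xi_1$, and for $z=(z',z'')\in\R^3\times\R^3$ let
\[
K(z)=|z|^{\alpha-6}\,u\big(\sqrt2z'/|z|\big)\,u\big(\sqrt2z''/|z|\big).
\]
If $x=(\xi,0)$ and $y=(0,\zeta)$ with $\xi,\zeta\in\mathbb{S}^2$, then $|x-y|=\sqrt2$ and $K(x-y)=-c_0u(\xi)u(\zeta)$, where $c_0=2^{(\alpha-6)/2}$. Consider the arc
\[
\Gamma=\Big\{\big(t,\ \sinh t,\ (1-t^2-\sinh^2t)^{1/2}\big):\ 0.1\le t\le0.2\Big\}\subset\mathbb{S}^2.
\]

A polynomial that vanishes on $\Gamma$ vanishes on $\mathbb{S}^2$. To see this, write it on the sphere as $A(\xi_1,\xi_2)+\xi_3B(\xi_1,\xi_2)$. Then $A^2=(1-\xi_1^2-\xi_2^2)B^2$ on $\Gamma$, and hence identically, since $t$ and $\sinh t$ are algebraically independent. As $1-\xi_1^2-\xi_2^2$ is not a square, $A=B=0$.

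Fix $D$, and let $Z$ be the dimension of the space of restrictions to $\mathbb{S}^2$ of polynomials of degree at most $D$. Each nonzero element of this space has finitely many zeros on $\Gamma$. So for any $M\ge Z$ we can choose distinct points $\xi^1,\dots,\xi^M\in\Gamma$, one at a time, such that any $Z$ of them form a set of uniqueness.

For small $\eta>0$ choose $\xi^{i,\pm}\in\mathbb{S}^2$ within $C\eta$ of $\xi^i$ with $u(\xi^{i,\pm})=\pm\eta$. Let $\omega$ and $\sigma$ be the counting measures on the $2M$ points $(\xi^{i,\pm},0)$ and $(0,\xi^{i,\pm})$ respectively. The operator has rank one, and $\fN=2c_0M\eta^2$.

Let $Q$ be a cube and let $p$ have degree at most $D$, with $\int_Qp^2d\sigma=1$. We estimate $\int_Qpu\,d\sigma$, where $u$ acts on the last three coordinates. Each coordinate is strictly monotone along $\Gamma$. So for small $\eta$ the cube $Q$ separates at most six of the pairs $\xi^{i,\pm}$, and these contribute at most $\sqrt6\,\eta$.

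If $Q$ contains fewer than $Z$ complete pairs, they contribute at most $\sqrt{2Z}\,\eta$. Otherwise the uniqueness property shows that, for small $\eta$, the Lipschitz norm of $p$ on the sphere is bounded independently of $\eta$, $Q$ and $p$. The complete pairs then contribute $O(\eta^2)$, which is at most $\eta$ if $\eta$ is small.

Hence $\fT\le C\sqrt{MZ}\,\eta^2$, even with integration over all of $\R^6$, and by symmetry the same bound holds for $\fT^\ast$. Thus $\fN\ge c\sqrt{M/Z}\,(\fT+\fT^\ast)$.

For each $D$ take $M=DZ$, and multiply $\sigma$ by a constant so that the sum of the two testing constants of degree $D$ equals $1$. Along the resulting sequence of pairs $\fN\to\infty$, while the testing constants of any fixed degree stay bounded. This proves part (2).

\begin{thebibliography}{LaSaShUrWi}

\bibitem[AlLuSaUr]{AlLuSaUr} M. Alexis, J. L. Luna Garcia, E. Sawyer and I. Uriarte-Tuero, \textit{Stability of weighted norm inequalities}, arXiv:2208.08400.

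\bibitem[AlSaUr]{AlSaUr} M. Alexis, E. Sawyer and I. Uriarte-Tuero, \textit{A $T1$ theorem for general smooth Calder\'on--Zygmund operators with doubling weights, and optimal cancellation conditions, II}, J. Funct. Anal. \textbf{285} (2023).

\bibitem[BiCuTrWi]{BiCuTrWi} K. Bickel, A. Culiuc, S. Treil and B. Wick, \textit{Two weight estimates with matrix measures for well localized operators}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem[CuTr]{CuTr} A. Culiuc and S. Treil, \textit{The Carleson embedding theorem with matrix weights}, Int. Math. Res. Not. (2019).

\bibitem[Hyt]{Hyt} T. Hyt\"onen, \textit{The two-weight inequality for the Hilbert transform with general measures}, Proc. Lond. Math. Soc. \textbf{117} (2018).

\bibitem[Lac]{Lac} M. Lacey, \textit{Two-weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. \textbf{163} (2014).

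\bibitem[LaSaShUr]{LaSaShUr} M. Lacey, E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \textit{Two-weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. \textbf{163} (2014).

\bibitem[LaSaShUrWi]{LaSaShUrWi} M. Lacey, E. Sawyer, C.-Y. Shen, I. Uriarte-Tuero and B. Wick, \textit{Two weight inequalities for the Cauchy transform from $\R$ to $\mathbb{C}_+$}, arXiv:1310.4820.

\bibitem[LaWi]{LaWi} M. Lacey and B. Wick, \textit{Two weight inequalities for Riesz transforms: uniformly full dimension weights}, arXiv:1312.6163.

\bibitem[LiShSaWi]{LiShSaWi} J. Li, C.-Y. Shen, E. Sawyer and B. Wick, \textit{Two-weight $T1$ theorem for fractional Riesz transforms: one measure supported on a $C^{1,\mathrm{Dini}}$ curve}, arXiv:2610.16123.

\bibitem[NTV]{NTV} F. Nazarov, S. Treil and A. Volberg, \textit{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. \textbf{190} (2003).

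\bibitem[RaSaWi]{RaSaWi} R. Rahm, E. Sawyer and B. Wick, \textit{Weighted Alpert wavelets}, J. Fourier Anal. Appl. \textbf{27} (2021).

\bibitem[Saw]{Saw} E. Sawyer, \textit{Energy conditions and twisted localizations of operators}, arXiv:1801.03706.

\bibitem[Saw2]{Saw2} E. Sawyer, \textit{A $T1$ theorem for general Calder\'on--Zygmund operators with comparable doubling weights, and optimal cancellation conditions}, arXiv:1906.05602.

\bibitem[SaShUr]{SaShUr} E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \textit{A geometric condition, necessity of energy, and two weight boundedness of fractional Riesz transforms}, arXiv:1310.4484.

\bibitem[SaShUr2]{SaShUr2} E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \textit{The two weight $T1$ theorem for fractional Riesz transforms when one measure is supported on a curve}, arXiv:1505.07822.

\end{thebibliography}

\end{document}
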